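\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\An}{\mathbb{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\bg}{\mathrm{bg}}
\newcommand{\mom}{\mathsf{m}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
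\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Sharp non-uniqueness for the Euler-$\alpha$ and second-grade fluid equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Euler-$\alpha$ equations are an inviscid regularization of the Euler equations, and adding viscosity to them gives the second-grade fluid equations. We determine the regularity at which uniqueness is lost, without external force and for every viscosity $\nu\geq0$. On $\T^2$, weak solutions in $C^0_tH^\beta_x$ are unique if and only if $\beta\geq2$. On $\T^n$, $n\geq2$, weak solutions in $L^\infty_tW^{1,p}_x$ are unique if and only if $p=\infty$. The counterexamples form a continuum of solutions with the same datum, and all of them satisfy the energy equality. They are produced by an instability which travels outward through infinitely many nested vortex rings.
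\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We study the Cauchy problem for a velocity $u$ and a pressure $\pi$ satisfying
\begin{subequations}\label{eq:main}
\begin{align}
\partial_t(u-\alpha^2\Delta u)+u\cdot\nabla(u-\alpha^2\Delta u)+(u-\alpha^2\Delta u)^j\nabla u^j+\nabla\pi&=\nu\Delta u\,,\\
\Div u&=0
\end{align}
\end{subequations}
on $\T^n\times[0,T]$, where $n\geq2$ and the torus has side $2\pi$. The length $\alpha>0$ and the viscosity $\nu\geq0$ are fixed. For $\nu=0$ this is the Euler-$\alpha$, or Lagrangian averaged Euler, system \cite{HMR}, which describes the geodesics of an $H^1$ metric on the group of volume preserving diffeomorphisms \cite{Shk98}. For $\nu>0$ it describes a fluid of second grade \cite{DF}.

The system is locally well-posed in $H^\beta$ for $\beta>\frac n2+1$ \cite{Shk98,Shk00}. In two dimensions smooth solutions are global \cite{CO,Bus}. For $\nu=0$, Oliver and Shkoller \cite{OS} proved existence and uniqueness in the plane when the potential vorticity $\curl(u-\alpha^2\Delta u)$ is a finite measure.

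\subsection{Conservation and uniqueness}

Smooth solutions obey the energy equality
\begin{equation}\label{eq:energy}
\mathcal H_\alpha(t)+2\nu\int_0^t\norm{\nabla u}_{L^2}^2dt'=\mathcal H_\alpha(0)\,,\qquad \mathcal H_\alpha:=\norm u_{L^2}^2+\alpha^2\norm{\nabla u}_{L^2}^2\,.
\end{equation}
For $\nu=0$, Beekie and Novack \cite{BN} used convex integration to show that, for some $\beta>1$, weak solutions in $C^0_tH^\beta_x$ are not unique and need not conserve $\mathcal H_\alpha$. They also showed that $\mathcal H_\alpha$ is conserved in $L^3_tB^s_{3,\infty}$ for $s>1$ (see also \cite{BT}), and conjectured that this exponent is optimal. Non-uniqueness which comes from a violation of \eqref{eq:energy} therefore cannot persist beyond $H^{4/3}(\T^2)$, or beyond $W^{1,3}$, and the well-posedness theory begins well above these spaces. This leaves a question: \emph{is uniqueness restored together with the conservation law, and if not, where is it restored?} We give the following answer.

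\begin{theorem}\label{thm:rough}
Let $\alpha>0$, $\nu\geq0$ and $T>0$.
\begin{enumerate}
\item Let $\beta\geq1$. Weak solutions of \eqref{eq:main} in $C^0([0,T];H^\beta(\T^2))$ are determined by their initial data if and only if $\beta\geq2$.
\item Let $n\geq2$ and $2\leq p\leq\infty$. Weak solutions of \eqref{eq:main} in $L^\infty(0,T;W^{1,p}(\T^n))$ are determined by their initial data if and only if $p=\infty$.
\end{enumerate}
In both cases the counterexamples satisfy \eqref{eq:energy}.
\end{theorem}

\subsection{Definition of weak solution}

Write $(\nabla u)_{lk}=\partial_ku^l$ and $D_t=\partial_t+u\cdot\nabla$, and for a matrix $M$ put
\[
S(M)=\alpha^2(MM^T-M^TM)-\nu M\,.
\]
For $\nu=0$ the next definition is that of \cite{BN}.

\begin{definition}
A vector field $u\in C^0([0,T];H^1(\T^n))$, divergence free and of zero mean, is a weak solution of \eqref{eq:main} if
\begin{equation}\label{eq:weak}
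\int_0^T\!\!\int_{\T^n}u\cdot D_t\varphi+\alpha^2\,\nabla u:D_t\nabla\varphi+S(\nabla u):\nabla\varphi\,dx\,dt=0
\end{equation}
for every smooth divergence free $\varphi$ with compact support in $\T^n\times(0,T)$.
\end{definition}

The identity \eqref{eq:weak} is stable under convergence in $C^0_tH^1_x$. A weak solution on $\T^2$ is also a weak solution on $\T^n$, if we give it zero additional components and no dependence on the additional variables.

\subsection{Rigidity for weak solutions}

The positive half of Theorem~\ref{thm:rough} is the following statement, which is proved in Appendix~\ref{app:unique}.

\begin{proposition}[Uniqueness]\label{prop:unique}
Two weak solutions with the same initial datum coincide in each of the following cases:
\begin{enumerate}
\item $n\geq2$ and both belong to $L^\infty(0,T;W^{1,\infty}(\T^n))$;
\item $n=2$ and both belong to $L^\infty(0,T;H^2(\T^2))$.
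\end{enumerate}
\end{proposition}

The second case is a routine application of the energy method of Yudovich \cite{Yud}. That method does not apply in the first case, because the $H^1$ estimate for a difference of solutions involves $\nabla^2u$. There we combine the Lagrangian formulation of \cite{EM,Shk98} with Yudovich's use of large exponents.

\subsection{Results and main ideas}

Let $x^\perp=(-x_2,x_1)$. We call a function $f$ \emph{symmetric} if $f(x^\perp)=f(x)$, and a vector field $u$ symmetric if $u(x^\perp)=u(x)^\perp$. Since $\bigcap_{\beta<2}H^\beta(\T^2)\subset\bigcap_{p<\infty}W^{1,p}(\T^2)$, Theorem~\ref{thm:rough} follows from Proposition~\ref{prop:unique} and our main result.

\begin{theorem}\label{thm:main}
Let $\alpha>0$, $\nu\geq0$, $T>0$, and let $\bar u$ be a smooth, symmetric, divergence free field on $\T^2$. There are a smooth azimuthal field $U$ supported in an annulus and sequences $A_k\to\infty$, $\ell_k\to0$ such that, for all large $k_0$, the datum
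\begin{equation}\label{eq:datum}
u_0=\bar u+\sum_{k\geq k_0}U_k\,,\qquad U_k(x)=A_k\ell_k\,U(x/\ell_k)\,,
\end{equation}
has the following property. For every $t_0\in(0,T]$ there are weak solutions $u^z$, $z\in\mathbb S^1$, with $u^z(0)=u_0$, no two of which coincide on $[0,t_0]$. Each $u^z$ belongs to $C^0([0,T];H^\beta(\T^2))$ for all $\beta<2$, satisfies \eqref{eq:energy}, and obeys
\begin{equation}\label{eq:pointwise}
|\nabla u^z(x,t)|\leq C\exp\big(\big|\log|x|\big|^{1/3}\big)\qquad\text{for a.e. }x\in[-\pi,\pi]^2\,.
\end{equation}
Moreover $u_0\to\bar u$ as $k_0\to\infty$, in $H^\beta$ for all $\beta<2$.
\end{theorem}

Thus data of non-uniqueness are dense in $H^\beta$, $\beta<2$, among symmetric divergence free fields. If $\nu=0$ and $\bar u=0$, then $u_0$ is a steady state, being a sum of circular flows with disjoint supports.

\begin{remark}
In three dimensions our solutions do not depend on $x_3$. They show non-uniqueness in $C^0_tH^\beta_x$ for $\beta<2$, and Proposition~\ref{prop:unique} gives uniqueness for $\beta>\frac52$. We do not settle the range $2\leq\beta\leq\frac52$ on $\T^3$.
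\end{remark}

The proof does not use convex integration. Each ring $U_k$ is linearly unstable, with growth rate proportional to $A_k$. We perturb ring $N$. The perturbation grows and its far field perturbs ring $N-1$, which grows in turn, and so on. The time taken to reach a given ring is bounded independently of $N$, so an effect survives in the limit $N\to\infty$.

This strategy is not new. The heuristic goes back to Lorenz \cite{Lor}, and Vishik \cite{Vis} first derived non-uniqueness for the forced Euler equations from an unstable vortex. The closest earlier work is that of Coiculescu \cite{Coi1,Coi2}, who used nested rings, an instability propagating outward, and a compactness argument to prove non-uniqueness for the unforced planar Euler equations ($\alpha=\nu=0$) with vorticity in every $L^p$, $p<\infty$. Non-uniqueness for that problem was also proved by Choi \cite{Choi} and by Hou, Qin, Song and Zhang \cite{HQSZ}. We use no results from these papers. Our ring is a smoothed pair of interfaces, as in Rayleigh's classical example and in \cite{CFMS}, and we use rotational symmetry to control the velocity near the origin, as in \cite{EJ}. Three points have to be addressed.

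\emph{Compactness.} For $\alpha=0$ the $L^p$ norms of the vorticity are conserved, so every approximate solution stays in the desired class. For $\alpha>0$ there is no such bound. The datum \eqref{eq:datum} has potential vorticity of infinite mass, and the energy gives only weak compactness in $H^1$, which does not suffice for \eqref{eq:weak}. Even the existence of one solution requires control of each ring long after it has left the linear regime. We obtain this in Proposition~\ref{prop:confine}. The near conservation of its own energy stops a ring from spreading outward, and the smoothing of the biharmonic kernel stops it from approaching the origin. The rings therefore stay apart up to time $T$.

\emph{A lower bound.} The signal sent by a ring during its linear stage could be cancelled by the signal it sends afterwards, about which we know little. We take $A_{k+1}/A_k=1+\delta^2$, so that neighbouring rings are almost resonant. The linear stage ends at amplitude $\delta$ and then contributes $\delta\cdot\delta^{-2}$, while the nonlinear stage contributes $O(1)$.

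\emph{Telling the solutions apart.} If $\nu>0$ or $\bar u\neq0$, there is no explicit solution to compare with. We show instead that the phase with which the instability reaches a given ring depends on the phase of the initial perturbation through a map of degree one. Hence every phase $z\in\mathbb S^1$ occurs.

\section{Iteration Scheme}

Until the appendices $n=2$, and $(r,\theta)$ are polar coordinates. Write $u=\nabla^\perp\psi$, $\omega=\Delta\psi$ and $q=\Delta\omega-\alpha^{-2}\omega$. With $\mu=\nu/\alpha^2$, the curl of \eqref{eq:main} is
\[
\partial_tq+u\cdot\nabla q=-\mu(q+\alpha^{-2}\omega)\,.
\]
If $\mu>0$, we take $e^{\mu t}u$ as the new unknown and $(1-e^{-\mu t})/\mu$ as the new time. Keeping the same letters, we arrive at
\begin{equation}\label{eq:q}
\partial_tq+u\cdot\nabla q=-\kappa(t)\,\omega\,,\qquad q=\Delta^2\psi-\alpha^{-2}\Delta\psi\,,
\end{equation}
where $\kappa(t)=\mu\alpha^{-2}(1-\mu t)^{-1}$ is smooth on the new interval $[0,T]$. Smooth data give unique global smooth solutions, which depend continuously on the data \cite{CO,Bus}. By uniqueness, symmetry is preserved.

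At small scales $q\approx\Delta^2\psi$. We let
\[
G(x)=\frac{|x|^2\log|x|}{8\pi}\,,\qquad K=\nabla^\perp G\,,
\]
so that $G$ is the fundamental solution of $\Delta^2$ on $\R^2$. Convolutions with $G$ and $K$ are always taken on $\R^2$. A symmetric $f$ of zero mean has vanishing first moments, and therefore
\begin{equation}\label{eq:scaling}
K*\big(\ell^{-2}f(\cdot/\ell)\big)=\ell\,(K*f)(\cdot/\ell)\,.
\end{equation}
We also set $\mom[f]=\int f\,r^4e^{-4i\theta}\,dx$.

\subsection{The building block}

The next lemma is proved in Appendix~\ref{app:ring}.

\begin{lemma}[An unstable ring]\label{lem:ring}
There exist
\begin{itemize}
\item closed annuli $\An_0\subset\operatorname{int}\An$ centered at the origin, and a smooth radial weight $w>0$ on $\An$,
\item a radial $\Psi\in C_c^\infty(\R^2)$ such that $U=\nabla^\perp\Psi$ and $Q=\Delta^2\Psi$ are supported in $\An_0$,
\item smooth functions $\phi=\phi_0(r)e^{4i\theta}$, supported in $\An_0$, and $\zeta=\zeta_0(r)e^{-4i\theta}$ on $\An$,
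\item numbers $\lambda\in\mathbb C$ and $0<\sigma'<\sigma:=\re\lambda$,
\end{itemize}
with the following properties. For smooth symmetric $g$ supported in $\An$, set
\[
\cL g=-U\cdot\nabla g-(K*g)\cdot\nabla Q\,,\qquad a[g]=\int_\An g\,\zeta\,dy\,,
\]
and let $\langle\cdot,\cdot\rangle$ and $\norm\cdot$ be the inner product and norm of $L^2(\An,w\,dy)$. Then:
\begin{enumerate}
\item $\cL\phi=\lambda\phi$, $a[\phi]=1$, and $a[\cL g]=\lambda a[g]$;
\item $\langle\cL g,g\rangle\leq\sigma'\norm g^2$ if $g$ is real and $a[g]=0$;
\item $c_*:=-\dfrac1{192\pi}\,\mom[\phi]\;a\big[\nabla^\perp(r^{-2}e^{4i\theta})\cdot\nabla Q\big]\neq0$.
\end{enumerate}
\end{lemma}

The third property says that the unstable mode both emits and receives the leading far field. For real $g$ we write $g=2\re(a[g]\phi)+\tilde g$, so that $a[\tilde g]=0$.

\subsection{Approximate solutions and inductive estimates}

For a small $\delta>0$ we define
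\begin{equation}\label{eq:params}
L=1+\delta^2,\quad\gamma=1-\frac{\delta^2}4,\quad A_k=L^k,\quad\ell_k=e^{-k^3},\quad\rho_k=\frac{\ell_{k+1}}{\ell_k},\quad\eps_k=\rho_k^4\,.
\end{equation}
Implicit constants may depend on $\alpha,\nu,T,\bar u$ and the objects in Lemma~\ref{lem:ring}, but not on $\delta$, $k_0$ or any running index. We first take $\delta$ small and then $k_0$ large. The symbol $o(1)$ denotes a quantity which tends to zero as $k_0\to\infty$ with $\delta$ fixed, uniformly in everything else. Ring indices are always at least $k_0$. The elementary inequalities between the parameters are collected in Subsection~\ref{ss:params}.

Let $Q_k=A_k\ell_k^{-2}Q(\cdot/\ell_k)$, so that $K*Q_k=U_k$, and let $c_0=|c_*/\lambda|$. For $N\geq k_0$ and $\vartheta\in\R/2\pi\mathbb Z$, let $u=u^{N,\vartheta}$ be the smooth solution of \eqref{eq:q} with datum $q(0)=\sum_{l\leq N}q_l(0)+q_\bg(0)$, where
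\begin{align*}
q_l(0)&=Q_l\quad(l<N)\,,\qquad q_N(0)=Q_N+A_N\ell_N^{-2}\,2\re\Big(\frac{c_0\eps_N}{\delta}e^{i\vartheta}\phi(\cdot/\ell_N)\Big),\\
q_\bg(0)&=(\Delta-\alpha^{-2})\curl\bar u-\alpha^{-2}\sum_{l\leq N}\curl U_l\,.
\end{align*}
Thus $u^{N,\vartheta}(0)$ is $\bar u+\sum_{l\leq N}U_l$ plus a perturbation of ring $N$. We split $q=\sum_lq_l+q_\bg$ at all times by solving
\begin{equation}\label{eq:split}
\partial_tq_l+u\cdot\nabla q_l=0\,,\qquad\partial_tq_\bg+u\cdot\nabla q_\bg=-\kappa\omega\,.
\end{equation}
All of these functions are symmetric and have zero mean, and
\begin{equation}\label{eq:mass}
\norm{q_l(t)}_{L^1}\les A_l\,,\qquad\norm{q_l(t)}_{L^\infty}\les A_l\ell_l^{-2}\,.
\end{equation}

\begin{proposition}[Confinement]\label{prop:confine}
If $k_0$ is large, the following hold for all $N$, $\vartheta$ and $t\in[0,T]$.
\begin{enumerate}
\item $q_l(t)$ is supported in $\cA_l=\{A_l^{-2}\ell_l\leq|x|\leq A_l^3\ell_l\}$. If $\supp q_l(t')\subset\ell_l\An$ for some $t'\leq t$, then $|x|\les\ell_l(1+A_l(t-t'))^2$ on $\supp q_l(t)$.
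\item On $[-\pi,\pi]^2$ we have $u=\sum_lK*q_l+u_\bg$, where $|u_\bg-\Omega(t)x^\perp|\les|x|^{5/2}$ and $|\Omega(t)|\les1$.
\item $u(t)$ is bounded in $H^\beta$ for each $\beta<2$ and satisfies \eqref{eq:pointwise}, with constants independent of $N$, $\vartheta$, $t$.
\end{enumerate}
\end{proposition}

We follow ring $i$ in its own variables. Let
\[
g_i(y,t)=A_i^{-1}\ell_i^2\,(q_i-Q_i)(\ell_iy,t)\,,\qquad v_i(y,t)=(A_i\ell_i)^{-1}u(\ell_iy,t)-U(y)\,,
\]
and
\[
a_i=a[g_i]\,,\qquad Y_i=|a_i|+\norm{\tilde g_i}\,,\qquad\mathsf f_i(t)=\ell_i\exp\big(\min\{2\sigma A_it,1\}\big).
\]
The norm $\norm{v_i}_\infty$ is always taken over $\An$. Since $U$ is azimuthal, $A_i\norm{v_i}_\infty$ bounds the radial speed of a particle in $\An$. Hence, with $d_0=\operatorname{dist}(\An_0,\partial\An)$,
\begin{equation}\label{eq:stay}
\int_0^tA_i\norm{v_i}_\infty dt'<d_0\quad\Longrightarrow\quad\supp g_i(t)\subset\operatorname{int}\An\,.
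\end{equation}

The induction runs downward in $k$. We say that $(\mathrm H_k)$ holds at time $t_{k+1}$ if at that time
\begin{subequations}\label{eq:H}
\begin{gather}
\frac{c_0}2\leq\frac{\delta|a_k|}{\eps_k}\leq2c_0\,,\qquad\norm{\tilde g_k}\leq\eps_k\,,\label{eq:Ha}\\
Y_i\leq\max\big\{(\ell_{k+1}/\ell_i)^{4\gamma},\mathsf f_i\big\}\quad(i<k)\,,\label{eq:Hb}\\
t_{k+1}\leq\sum_{l>k}\frac{l^3}{A_l}\,,\qquad\int_0^{t_{k+1}}A_i\norm{v_i}_\infty dt\leq C_0t_{k+1}\quad(i\leq k)\,,\label{eq:Hc}
\end{gather}
\end{subequations}
and, when $k<N$, $\supp g_{k+1}\subset\An$. Here $C_0$ is the implicit constant in \eqref{eq:v} below. By construction, $(\mathrm H_N)$ holds at $t_{N+1}=0$.

\begin{proposition}[Iteration]\label{prop:iterate}
Let $\delta$ be small and $k_0$ large. Suppose that $k_0\leq k\leq N$ and that $(\mathrm H_k)$ holds at $t_{k+1}$. Then there is a time $t_k$, with $t_{k+1}<t_k\leq\sum_{l\geq k}l^3/A_l$, such that $|a_k(t_k)|=\delta$ and, on $[t_{k+1},t_k]$,
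\begin{equation}\label{eq:grow}
a_k(t)=a_k(t_{k+1})\,e^{\lambda A_k(t-t_{k+1})}(1+O(\delta))\,,\qquad\frac d{dt}|a_k|\geq\frac\sigma2A_k|a_k|\,,\qquad Y_i\leq\frac\delta2\quad(i<k)\,.
\end{equation}
If $k>k_0$, then $(\mathrm H_{k-1})$ holds at $t_k$, and
\begin{equation}\label{eq:transfer}
a_{k-1}(t_k)=\frac{c_*}{\lambda}\,\frac{\eps_{k-1}}{\delta^2}\,a_k(t_k)\,(1+O(\delta))\,.
\end{equation}
\end{proposition}

We first deduce the main theorem from these two propositions.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $N$. Proposition~\ref{prop:iterate} gives times $0=t_{N+1}<t_N<\dots<t_{k_0}<T$, which depend on $\vartheta$. By \eqref{eq:grow},
\begin{equation}\label{eq:first}
|a_k(t)|\leq\delta\max\big\{\tfrac12,\,e^{-\sigma A_k(t_k-t)/2}\big\}\qquad(0\leq t\leq t_k)\,.
\end{equation}
So $t_k$ is the first time at which $|a_k|=\delta$, and the crossing is transversal. Since $a_k$ is continuous in $(t,\vartheta)$, the time $t_k$ is a continuous function of $\vartheta$.

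The closed curve $\vartheta\mapsto a_N(0)$ has winding number one about the origin. The factors $1+O(\delta)$ in \eqref{eq:grow} and \eqref{eq:transfer} have winding number zero, and so does $\exp(\lambda A_k(t_k-t_{k+1}))$. By induction, $\vartheta\mapsto a_k(t_k)$ has winding number one for every $k$. It therefore covers the circle of radius $\delta$.

Choose $k\geq k_0$ with $\sum_{l\geq k}l^3/A_l\leq t_0$, and let $z\in\mathbb S^1$. For each $N>k$ pick $\vartheta_N$ such that $a_k(t_k)=\delta z$. The solutions $u^{N,\vartheta_N}$ are bounded in $L^\infty_tH^\beta_x$ for every $\beta<2$, and by \eqref{eq:weak} their time derivatives are bounded in a negative Sobolev space. Along a subsequence they converge in $C^0_tH^\beta_x$, for all $\beta<2$, and $t_k$ converges to some $t_*\leq t_0$. After undoing the change of variables, the limit $u^z$ is a weak solution satisfying \eqref{eq:energy} and \eqref{eq:pointwise}. For $1<\beta<2$, both $U_l$ and the perturbation of ring $l$ have $H^\beta$ norm $O_\beta(A_l\ell_l^{2-\beta})$. Hence $u^z(0)=u_0$, and $u_0\to\bar u$ as $k_0\to\infty$.

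It remains to recover $z$ from $u^z$. The functions $q_k$ are bounded and equicontinuous in time with values in $H^{-1}$. Along a further subsequence they converge weakly in $L^2$, uniformly in time, to a bounded solution of the transport equation with velocity $u^z$ and datum $Q_k$. Bounded solutions of the transport equation with a divergence free velocity in $L^1_tW^{1,1}_x$ are unique \cite{DL}. So the limit of the functions $a_k$ on $[0,t_0]$ is determined by the restriction of $u^z$ to $[0,t_0]$. By \eqref{eq:first}, this limit first has modulus $\delta$ at time $t_*$, and its value there is $\delta z$.
\end{proof}

\section{Technical Preliminaries}

\subsection{The biharmonic kernel}

Let $s=\log r$ and $D=\partial_s$. Then
\[
\Delta^2\big(r\chi(s)e^{im\theta}\big)=r^{-3}\big(D^2-(m-1)^2\big)\big(D^2-(m+1)^2\big)\chi\;e^{im\theta}\,.
\]
For $m\geq4$, the decaying fundamental solution of the operator on the right is
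\begin{equation}\label{eq:Gm}
\cG_m(s)=\frac1{8m}\left(\frac{e^{-(m-1)|s|}}{m-1}-\frac{e^{-(m+1)|s|}}{m+1}\right)=\frac1{4m}\int_{|s|}^\infty e^{-m\tau}\sinh\tau\,d\tau\,.
\end{equation}
For compactly supported $h$ we have
\begin{equation}\label{eq:modes}
G*\big(r^{-3}h(s)e^{\pm im\theta}\big)=r\,(\cG_m*h)(s)\,e^{\pm im\theta}\,.
\end{equation}
Indeed, the difference of the two sides is biharmonic on $\R^2$, has angular frequency $m\geq4$, and grows more slowly than $r^3$.

\begin{lemma}[Near and far fields]\label{lem:kernel}
Let $f$ be real, bounded, symmetric, of zero mean, and compactly supported in $\R^2\setminus\{0\}$. Then
\begin{equation}\label{eq:C2}
\norm{\nabla^2K*f}_{L^\infty}\les\norm f_{L^1}^{1/2}\norm f_{L^\infty}^{1/2}\,.
\end{equation}
If $f$ vanishes on $\{|y|<R\}$, there is $\Omega\in\R$ such that, for $|x|\leq R/2$,
\begin{equation}\label{eq:hole}
|K*f(x)-\Omega x^\perp|\les\norm f_{L^1}R^{-2}|x|^3\,.
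\end{equation}
If $f$ vanishes on $\{|y|>R\}$, then for $r=|x|\geq2R$,
\begin{align}
|K*f|+r\,|\nabla K*f|&\les\norm f_{L^1}R^2r^{-1}\,,\label{eq:far}\\
\partial_\theta(G*f)&=\frac1{96\pi}\,\partial_\theta\re\big(\mom[f]\,r^{-2}e^{4i\theta}\big)+O\big(\norm f_{L^1}R^6r^{-4}\big).\label{eq:farmode}
\end{align}
In particular, the radial component of $K*f$ is $O(\norm f_{L^1}R^4r^{-3})$ there.
\end{lemma}

\begin{proof}
We have $|\nabla^jK(x)|\les|x|^{1-j}$ for $j\geq2$, which gives \eqref{eq:C2}. A symmetric vector field is odd. If it is $C^2$ and divergence free, then at the origin its value and second derivatives vanish, and its gradient is traceless and commutes with $x\mapsto x^\perp$. Its Taylor polynomial of degree two is therefore $\Omega x^\perp$, and \eqref{eq:hole} follows. For \eqref{eq:far}, expand $K(x-y)$ to first order in $y$ and use the vanishing moments of $f$. For \eqref{eq:farmode}, apply \eqref{eq:modes} to each frequency $m\in\{4,8,\dots\}$ of $f$. The first exponential in $\cG_4$ gives the main term, and all other terms sum to the stated error.
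\end{proof}

\subsection{A single ring}

By \eqref{eq:scaling} and Proposition~\ref{prop:confine}, on $\An$ we have
\begin{equation}\label{eq:e}
v_i=K*g_i+e_i\,,\qquad e_i(y)=(A_i\ell_i)^{-1}\Big(u_\bg+\sum_{l\neq i}K*q_l\Big)(\ell_iy)\,.
\end{equation}
Since $U\cdot\nabla Q=0$, the first equation of \eqref{eq:split} becomes
\begin{equation}\label{eq:g}
\partial_tg_i=A_i\big(\cL g_i-v_i\cdot\nabla g_i+F_i\big)\,,\qquad F_i:=-e_i\cdot\nabla Q\,.
\end{equation}
Only the radial component of $e_i$ enters $F_i$.

\begin{lemma}[Amplitude equations]\label{lem:single}
While $g_i$ is supported in the interior of $\An$, we have $\norm{K*g_i}_\infty\les Y_i$ and, for almost every time,
\begin{subequations}\label{eq:single}
\begin{align}
A_i^{-1}\tfrac d{dt}a_i&=\lambda a_i+a[F_i]+O(\norm{v_i}_\infty Y_i)\,,\label{eq:singlea}\\
A_i^{-1}\tfrac d{dt}\norm{\tilde g_i}&\leq\sigma'\norm{\tilde g_i}+C\norm{v_i}_\infty Y_i+C\norm{F_i}\,,\label{eq:singleb}\\
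A_i^{-1}\tfrac d{dt}Y_i&\leq\sigma Y_i+C\norm{v_i}_\infty Y_i+C\norm{F_i}\,.\label{eq:singlec}
\end{align}
\end{subequations}
\end{lemma}

\begin{proof}
We drop the index. The first claim holds because $K$ is locally bounded. Applying $a[\cdot]$ to \eqref{eq:g} and using $a[v\cdot\nabla g]=-\int g\,v\cdot\nabla\zeta$ gives \eqref{eq:singlea}. Subtracting the equation for $2\re(a\phi)$ from \eqref{eq:g}, we get
\[
A^{-1}\partial_t\tilde g=\cL\tilde g-v\cdot\nabla\tilde g-2\re(a\,v\cdot\nabla\phi)+2\re\big(a[v\cdot\nabla g]\,\phi\big)+\tilde F\,.
\]
We pair this with $\tilde g$. Lemma~\ref{lem:ring} and the identity $\langle v\cdot\nabla\tilde g,\tilde g\rangle=-\frac12\int\tilde g^2\,v\cdot\nabla w$ give \eqref{eq:singleb}. Together, \eqref{eq:singlea} and \eqref{eq:singleb} imply \eqref{eq:singlec}.
\end{proof}

\section{Confinement of the Rings}

\begin{proof}[Proof of Proposition~\ref{prop:confine}]
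Initially each $q_l$ is supported in the interior of $\cA_l$. We work on the maximal time interval on which $\supp q_l\subset\cA_l$ for all $l$, and show that the supports remain in the interiors. Write $\psi_l=G*q_l$ and $u_l=K*q_l$.

\emph{Step 1: the background.} As $q_l$ has zero mean, its Fourier coefficients satisfy $|\hat q_l(\xi)|\les A_l\min\{1,A_l^3\ell_l|\xi|\}$. Thus $\norm{q_l}_{H^{\beta-3}}\les_\beta A_l(A_l^3\ell_l)^{2-\beta}$ for $1<\beta<2$. These bounds are summable, so
\begin{equation}\label{eq:Hbeta}
\norm u_{H^\beta}\les\norm q_{H^{\beta-3}}\les_\beta1+\norm{q_\bg}_{L^4}\,.
\end{equation}
By \eqref{eq:split}, $\frac d{dt}\norm{q_\bg}_{L^4}\les\norm\omega_{L^4}\les\norm u_{H^{3/2}}$. Since $\norm{q_\bg(0)}_{L^4}\les1$, Gr\"onwall's inequality gives $\norm{q_\bg}_{L^4}+\norm\omega_{L^4}\les1$. In particular the right side of \eqref{eq:Hbeta} is bounded.

On the torus, $\psi=\Delta^{-2}(\sum_lq_l+q_\bg+\alpha^{-2}\omega)$. The periodic kernel of $\Delta^{-2}$ is $G+H$, with $H$ smooth on $[-4,4]^2$. Hence on $[-\pi,\pi]^2$,
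\[
u_\bg=\sum_l\nabla^\perp H*q_l+\nabla^\perp\Delta^{-2}(q_\bg+\alpha^{-2}\omega)\,.
\]
The $l$-th term of the sum is $O(A_l^4\ell_l)$ in $C^3$, and the last term is bounded in $W^{3,4}\subset C^{2,1/2}$. As $u_\bg$ is symmetric and divergence free, Taylor expansion at the origin proves the second assertion of the proposition.

\emph{Step 2: a ring sees an almost rigid rotation.} Let $x\in\cA_l$. We apply \eqref{eq:hole} to the rings $l'<l$, \eqref{eq:far} to the rings $l'>l$, and Step 1 to the background. This gives a number $\Omega_l(t)$ such that
\[
|u-u_l-\Omega_lx^\perp|\les\sum_{l'<l}A_{l'}^5A_l^9\frac{\ell_l^3}{\ell_{l'}^2}+\sum_{l'>l}A_{l'}^7A_l^2\frac{\ell_{l'}^2}{\ell_l}+(A_l^3\ell_l)^{5/2}\,.
\]
Each term carries a factor $\rho_{l-1}^2\ell_l$, up to powers of the amplitudes. By \eqref{eq:P1} and \eqref{eq:P2},
\begin{equation}\label{eq:rigid}
|u-u_l-\Omega_lx^\perp|\leq\rho_{l-1}\ell_l\qquad\text{on }\cA_l\,.
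\end{equation}

\emph{Step 3: the energy of a ring.} Let $E_l=\int q_l\psi_l$. Since $\psi_l$ grows at most logarithmically and $\nabla^j\psi_l=O(|x|^{-j})$ at infinity for $j\geq1$, we have $E_l=\norm{\nabla u_l}_{L^2(\R^2)}^2$. By scaling, $E_l(0)\les A_l^2\ell_l^2$. Next, $u_l\cdot\nabla\psi_l=0$, and $\int q_l\,x^\perp\cdot\nabla\psi_l=0$ because $G$ is radial. Therefore
\[
\frac d{dt}E_l=2\int q_l\,u\cdot\nabla\psi_l=2\int q_l\,(u-u_l-\Omega_lx^\perp)\cdot\nabla\psi_l\,.
\]
On $\cA_l$ we have $|\nabla\psi_l|\les A_l^5\ell_l$, since $|K(x)|\les|x|\,|\log|x||$ near the origin. By \eqref{eq:rigid}, $|\frac d{dt}E_l|\les A_l^6\rho_{l-1}\ell_l^2$, and so $E_l\les A_l^2\ell_l^2$ at all times. From \eqref{eq:mass} and \eqref{eq:C2} we have $\norm{\nabla^2u_l}_{L^\infty}\les A_l/\ell_l$. Interpolation now gives
\begin{equation}\label{eq:ul}
\norm{\nabla u_l}_{L^\infty}\les\norm{\nabla u_l}_{L^2}^{1/2}\norm{\nabla^2u_l}_{L^\infty}^{1/2}\les A_l\,,\qquad\norm{\nabla u_l}_{L^4}\les A_l\ell_l^{1/2}\,.
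\end{equation}

\emph{Step 4: particle paths.} Since $u_l(0)=0$, Morrey's inequality gives $|u_l(x)|\les A_l(\ell_l|x|)^{1/2}$. Since $\nabla u_l(0)$ generates a rotation, the radial component of $u_l$ is also $O(A_l|x|^2/\ell_l)$. On $\cA_l$, both bounds exceed $\rho_{l-1}\ell_l$. By \eqref{eq:rigid}, the distance $r(t)$ from the origin of a particle in $\supp q_l$ satisfies
\[
|\dot r|\les A_l\min\big\{(\ell_lr)^{1/2},\,r^2/\ell_l\big\}\,.
\]
If the particle lies in $\ell_l\An$ at time $t'$, integration yields
\[
\frac{\ell_l}{1+A_l(t-t')}\les r(t)\les\ell_l\big(1+A_l(t-t')\big)^2\,.
\]
Taking $t'=0$ shows that the particle stays in the interior of $\cA_l$ when $k_0$ is large. The maximal interval is therefore $[0,T]$, and the first assertion follows.

It remains to prove \eqref{eq:pointwise}. Let $k\geq k_0$ be the least index with $|x|\geq\ell_{k+1}$. We use \eqref{eq:ul} for $l\leq k+1$ and \eqref{eq:far} for $l\geq k+2$, and obtain $|\nabla u(x)|\les k2^k\les e^k$. Either $k=k_0$ or $k\leq|\log|x||^{1/3}$, which finishes the proof.
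\end{proof}

\section{Amplitude Estimates}

In this section we prove Proposition~\ref{prop:iterate}. Assume $(\mathrm H_k)$, and set
\[
\tau=A_k(t-t_{k+1})\,,\qquad X=\eps_ke^{\sigma\tau}\,,\qquad b_i=\max\big\{\big(X\ell_k^4/\ell_i^4\big)^\gamma,\ \mathsf f_i(t)\big\}\quad(i<k)\,.
\]
We regard all quantities as functions of $\tau$, and a prime denotes $d/d\tau$. Hypothesis \eqref{eq:Hb} says that $Y_i\leq b_i$ at $\tau=0$. Let $[0,\bar\tau]$ be the maximal interval on which
\begin{subequations}\label{eq:boot}
\begin{gather}
|a_k|\leq\delta\,,\label{eq:boota}\\
\frac12\leq\frac{|a_k|}{|a_k(0)|e^{\sigma\tau}}\leq2\,,\qquad\norm{\tilde g_k}\leq|a_k|\,,\label{eq:bootb}\\
Y_i\leq2b_i\quad(i<k)\,,\qquad\int_0^tA_i\norm{v_i}_\infty dt'\leq\frac{d_0}2\quad(i\leq k)\,.\label{eq:bootc}
\end{gather}
\end{subequations}
All of these are strict at $\tau=0$. By \eqref{eq:stay}, Lemma~\ref{lem:single} applies to the rings $i\leq k$ on this interval. By \eqref{eq:Ha} and \eqref{eq:Hc},
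\begin{equation}\label{eq:sizes}
Y_k\approx|a_k|\approx\frac X\delta\,,\qquad\eps_k\leq X\les\delta^2\,,\qquad\bar\tau\les k^2\,,\qquad t\leq\sum_{l\geq k}\frac{l^3}{A_l}=o(1)\,.
\end{equation}
In particular $X\leq1$. We will improve \eqref{eq:bootb} and \eqref{eq:bootc}. It then follows that $|a_k(\bar\tau)|=\delta$, and we let $t_k=t_{k+1}+\bar\tau/A_k$.

The definition of $b_i$ gives, for $l<i<k$,
\begin{equation}\label{eq:bcompare}
b_l\les\frac{\ell_l}{\ell_i}\,b_i\,,\qquad b_i\les\Big(\frac{\ell_l}{\ell_i}\Big)^{4\gamma}b_l\,,
\end{equation}
and also $b_i\les\rho_{k-1}^3+\ell_i$ for all $i<k$. Suppose that the maximum defining $b_i$ is attained by $\mathsf f_i$. Then $(\ell_{k+1}/\ell_i)^4\leq e\ell_i$, that is, $4(k+1)^3\geq5i^3-1$. Hence
\begin{equation}\label{eq:floor}
i\leq\frac{19}{20}k\qquad\text{and}\qquad A_it\leq L^{-k/20}\sum_{l\geq k}l^3L^{k-l}=o(1)\,.
\end{equation}
In particular $b_{k-1}=(\eps_{k-1}X)^\gamma$.

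\subsection{Interaction errors}

Let $i\leq k$. We estimate the terms of $e_i$ in \eqref{eq:e}. For $l\neq i$, the field $K*Q_l=U_l$ vanishes on $\ell_i\An$. So for $l\leq k$ we may replace $q_l$ by $q_l-Q_l$, which is supported in $\ell_l\An$ and has $L^1$ norm $O(A_lY_l)$. For $l<i$ we apply \eqref{eq:hole}, where $|\Omega|\les A_lY_l$ by \eqref{eq:scaling}. For $l>i$ we apply \eqref{eq:far} and \eqref{eq:farmode}.

The rings $l>k$ are no longer in the linear regime. Let $R_l$ be the outer radius of $\supp q_l$. Proposition~\ref{prop:confine} gives $R_{k+1}\les\ell_{k+1}(1+\tau)^2$, and $R_l\leq A_l^3\ell_l$ for all $l$. Therefore
\[
\sum_{l>k}\norm{q_l}_{L^1}R_l^j\les A_k\ell_{k+1}^j(1+\tau)^{2j}\qquad(j=2,4)\,.
\]
Adding the contribution of $u_\bg$, we obtain
\begin{align}
A_i\norm{e_i}_\infty&\les1+\sum_{l<i}A_lY_l+\sum_{i<l\leq k}\frac{\ell_l^2}{\ell_i^2}A_lY_l+A_k\frac{\ell_{k+1}^2}{\ell_i^2}(1+\tau)^4\,,\label{eq:ebound}\\
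\norm{F_i}&\les\ell_i^{3/2}+\sum_{l<i}\frac{\ell_i^2}{\ell_l^2}Y_l+\sum_{i<l\leq k}\frac{A_l}{A_i}\frac{\ell_l^4}{\ell_i^4}Y_l+\frac{A_k}{A_i}\frac{\ell_{k+1}^4}{\ell_i^4}(1+\tau)^8\,.\label{eq:Fbound}
\end{align}
Since $Y_l\les\rho_{k-1}^3+\ell_l$ for $l<k$, we have $\sum_{l<k}A_lY_l\les1$. The right side of \eqref{eq:ebound} is then $O(1)$, and
\begin{equation}\label{eq:v}
A_i\norm{v_i}_\infty\les1\quad(i<k)\,,\qquad\norm{v_k}_\infty\les|a_k|+A_k^{-1}\,.
\end{equation}

\subsection{The outer rings}

Let $i<k$. By \eqref{eq:bcompare}, the first sum in \eqref{eq:Fbound} is $O(\rho_{i-1}b_i)$, and the terms with $i<l<k$ contribute
\[
\les\sum_{i<l<k}A_l\Big(\frac{\ell_l}{\ell_i}\Big)^{4(1-\gamma)}b_i\leq\sum_lA_l\rho_{l-1}^{\delta^2}\,b_i=o(1)\,b_i\,.
\]
The term $l=k$ and the last term of \eqref{eq:Fbound} are together
\[
\les\delta^{-1}A_kX\frac{\ell_k^4}{\ell_i^4}\leq\delta^{-1}A_k\rho_{k-1}^{\delta^2}\,b_i=o(1)\,b_i\,.
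\]
Finally $\ell_i^{3/2}=o(1)\,b_i$. By \eqref{eq:singlec} and \eqref{eq:v},
\[
\tfrac d{dt}Y_i\leq A_i\big(\sigma Y_i+o(1)\,b_i\big).
\]
The first entry in the definition of $b_i$ grows at rate $\gamma\sigma A_k\geq\gamma L\sigma A_i$. When the second entry is the larger one, it grows at rate $2\sigma A_i$, by \eqref{eq:floor}. So \eqref{eq:P3} gives $\frac d{dt}b_i\geq(1+\frac{\delta^2}2)\sigma A_ib_i$ almost everywhere. Hence $\frac d{dt}(Y_i-b_i)\leq\sigma A_i(Y_i-b_i)$, and
\begin{equation}\label{eq:outer}
Y_i\leq b_i\leq\delta/2\qquad\text{on }[0,\bar\tau]\,.
\end{equation}
By \eqref{eq:Hc} and \eqref{eq:v}, we also have $\int_0^tA_i\norm{v_i}_\infty dt'\leq C_0t=o(1)$. This improves \eqref{eq:bootc} for $i<k$.

\subsection{The growing ring}

Take $i=k$ in \eqref{eq:Fbound}. By \eqref{eq:bcompare} and \eqref{eq:P2}, the first sum is
\[
\les\rho_{k-1}^2b_{k-1}\leq\rho_{k-1}^2\rho_k^{-\delta^2}X\leq\rho_kX\,.
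\]
Thus $\norm{F_k}\les\rho_kX+\eps_k(1+\tau)^8$. Put $\mathfrak e=\norm{v_k}_\infty+\norm{F_k}/|a_k|$. From \eqref{eq:bootb}, \eqref{eq:sizes} and \eqref{eq:v},
\[
\mathfrak e\les\delta e^{\sigma(\tau-\bar\tau)}+A_k^{-1}+\delta(1+\tau)^8e^{-\sigma\tau}\,,\qquad\text{and so}\qquad\sup\mathfrak e+\int_0^{\bar\tau}\mathfrak e\,d\tau\les\delta\,.
\]
Lemma~\ref{lem:single} now reads $a_k'=(\lambda+O(\mathfrak e))a_k$ and $\norm{\tilde g_k}'\leq\sigma'\norm{\tilde g_k}+C\mathfrak e|a_k|$. Using $\sigma'<\sigma$ and \eqref{eq:Ha}, we conclude that
\begin{equation}\label{eq:active}
a_k=a_k(0)e^{\lambda\tau}(1+O(\delta))\,,\qquad|a_k|'\geq\frac\sigma2|a_k|\,,\qquad\norm{\tilde g_k}\les\delta|a_k|\,.
\end{equation}
Moreover $\int_0^tA_k\norm{v_k}_\infty dt'\leq C_0t_{k+1}+\int_0^{\bar\tau}\mathfrak e\,d\tau\les\delta$. For small $\delta$ this improves the remaining bounds in \eqref{eq:bootb} and \eqref{eq:bootc}.

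Hence $|a_k(\bar\tau)|=\delta$, and \eqref{eq:grow} is proved. If $k>k_0$, we have also verified every part of $(\mathrm H_{k-1})$ except \eqref{eq:Ha}; here \eqref{eq:Hb} follows from \eqref{eq:outer} and $X\leq1$. We note that
\begin{equation}\label{eq:taubar}
e^{\sigma\bar\tau}\approx\delta^2/\eps_k\,.
\end{equation}

\subsection{Transfer to the next ring}

Let $k>k_0$, and abbreviate $\eps=\eps_{k-1}$. By \eqref{eq:farmode}, the part of $F_{k-1}$ produced by ring $k$ is
\[
-\frac{L\eps}{96\pi}\,\nabla^\perp\re\big(\mom[g_k]\,r^{-2}e^{4i\theta}\big)\cdot\nabla Q+O(\eps\rho_{k-1}^2Y_k)\,.
\]
By \eqref{eq:active}, $\mom[g_k]=a_k\big(\mom[\phi]+O(\delta)\big)$. This part of $F_{k-1}$ therefore has norm $O(\eps|a_k|)$, and $a[\cdot]$ maps it to $c_*L\eps a_k(1+O(\delta))$.

By \eqref{eq:Fbound}, \eqref{eq:bcompare} and \eqref{eq:P2}, the rest of $F_{k-1}$ has norm
\[
\les\ell_{k-1}^{3/2}+\rho_{k-2}(\eps X)^\gamma+\eps\eps_k(1+\tau)^8\les\rho_k^{\delta^2}\eps X^\gamma\,.
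\]
Put $\mathcal R=A_k^{-1}Y_{k-1}+\rho_k^{\delta^2}\eps X^\gamma$. Lemma~\ref{lem:single} and \eqref{eq:v} give
\begin{subequations}
\begin{align}
a_{k-1}'&=\frac\lambda La_{k-1}+c_*\eps\,a_k(1+O(\delta))+O(\mathcal R)\,,\label{eq:nexta}\\
\norm{\tilde g_{k-1}}'&\leq\frac{\sigma'}L\norm{\tilde g_{k-1}}+C\eps|a_k|+C\mathcal R\,,\label{eq:nextb}\\
Y_{k-1}'&\leq\frac\sigma LY_{k-1}+C\eps|a_k|+C\mathcal R\,.\label{eq:nextc}
\end{align}
\end{subequations}

We claim that the initial values and $\mathcal R$ are negligible. Let $P(\tau)=e^{\sigma(\bar\tau-\tau)/L}$. Since $e^{\sigma\bar\tau}\leq\eps_k^{-1}$ and $\eps_k\leq\eps$, the inequalities \eqref{eq:Hb} and \eqref{eq:P3} give
\begin{equation}\label{eq:neg1}
P(0)\,Y_{k-1}(0)\leq\eps_k^{-1/L}(\eps\eps_k)^\gamma\leq\eps\,\eps_k^{2\gamma-1-1/L}=o(1)\,\eps\,.
\end{equation}
As $\gamma>1/L$, the function $PX^\gamma$ is increasing, and so it is at most $1$. Also $\int_0^{\bar\tau}P|a_k|\,d\tau\les\delta\cdot\delta^{-2}$, because $1-1/L=\delta^2/L$. Since $\bar\tau/A_k=o(1)$, Gr\"onwall's inequality in \eqref{eq:nextc} yields $PY_{k-1}\les\eps/\delta$. Therefore
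\begin{equation}\label{eq:neg2}
\int_0^{\bar\tau}P\,\mathcal R\,d\tau\les\bar\tau\big(\delta^{-1}A_k^{-1}+\rho_k^{\delta^2}\big)\eps=o(1)\,\eps\,.
\end{equation}

We now integrate \eqref{eq:nexta}, using \eqref{eq:active}, \eqref{eq:neg1} and \eqref{eq:neg2}:
\[
a_{k-1}(\bar\tau)=c_*\eps\,a_k(\bar\tau)\int_0^{\bar\tau}e^{-\lambda\delta^2\tau/L}(1+O(\delta))\,d\tau+o(1)\,\eps\,.
\]
By \eqref{eq:taubar}, $e^{-\sigma\delta^2\bar\tau/L}=o(1)$. The integral thus equals $\lambda^{-1}\delta^{-2}(1+O(\delta))$, which proves \eqref{eq:transfer}. In particular $\delta|a_{k-1}(\bar\tau)|/\eps=c_0(1+O(\delta))$.

There is no resonance in \eqref{eq:nextb}, because $\sigma'<\sigma$. So
\[
\norm{\tilde g_{k-1}(\bar\tau)}\les\eps\delta\int_0^\infty e^{-(\sigma-\sigma')\tau}d\tau+o(1)\,\eps\les\delta\eps\,.
\]
For small $\delta$ we obtain \eqref{eq:Ha} with $k-1$ in place of $k$. This completes the proof of Proposition~\ref{prop:iterate}.\qed

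\subsection{Parameters and inequalities}\label{ss:params}

The parameters are chosen in the following order.
\begin{enumerate}
\item The ring is fixed by Lemma~\ref{lem:ring}. Together with $\alpha,\nu,T,\bar u$, it determines all implicit constants, including $C_0$.
\item We choose $\delta\in(0,\frac12]$ small enough to absorb these constants in the terms $O(\delta)$. By \eqref{eq:params},
\begin{equation}\label{eq:P3}
4(1-\gamma)=\delta^2\,,\qquad\gamma L\geq1+\frac{\delta^2}2\,,\qquad2\gamma-1-\frac1L=\frac{\delta^2}L-\frac{\delta^2}2>0\,.
\end{equation}
\item We choose $k_0$ large. Since $A_k$ grows geometrically and $\log\rho_k=-(3k^2+3k+1)$, for any $C,c>0$, possibly depending on $\delta$,
\begin{equation}\label{eq:P1}
\sum_{k\geq k_0}A_k^C\rho_{k-1}^c=o(1)\,,\qquad\sum_{k\geq k_0}\frac{k^C}{A_k}=o(1)\,.
\end{equation}
Moreover, for all $k\geq k_0$,
\begin{equation}\label{eq:P2}
\rho_k\leq\rho_{k-1}\leq\rho_{k-2}\leq\rho_k^{3/4}\,,\qquad\ell_{k-1}\leq\rho_k^8\,.
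\end{equation}
\end{enumerate}
None of these choices depends on $N$ or $\vartheta$.

\appendix

\section{Proof of Proposition~\ref{prop:unique}}\label{app:unique}

Let $u_1,u_2$ be the two solutions. Constants may depend on their norms but not on $p$. In both cases we find a Lipschitz function $y(t)\geq0$ which measures their difference and satisfies
\begin{equation}\label{eq:osgood}
y(0)=0\,,\qquad\dot y\leq Cp\,y^{1-2/p}\quad\text{for all }p\geq4\,.
\end{equation}
Then $y(t)\leq(2Ct)^{p/2}$, and letting $p\to\infty$ gives $y=0$ for $t<1/(2C)$. Repeating the argument gives $y=0$ on $[0,T]$.

\begin{proof}[The Lipschitz case]
Let $u$ be either solution, and let $\mathsf a=\partial_tu+\Div(u\otimes u)$. In the sense of distributions, $D_t\nabla u=\nabla\mathsf a-(\nabla u)^2$. With $\Sigma(M)=S(M)+\alpha^2M^2$, the identity \eqref{eq:weak} becomes the Stokes system
\begin{equation}\label{eq:stokes}
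\mathsf a-\alpha^2\Delta\mathsf a+\nabla\pi=-\Div\Sigma(\nabla u)\,,\qquad\Div\mathsf a=\tr\big((\nabla u)^2\big)\,.
\end{equation}
So $\nabla\mathsf a$ and $\pi$ are obtained from bounded functions by Fourier multipliers of order zero. The Calder\'on--Zygmund theorem gives $\norm{\mathsf a}_{W^{1,p}}+\norm\pi_{L^p}\les p$ for $p\geq2$, uniformly in time. In particular $\mathsf a$ is bounded, and $u$ is Lipschitz in space and time.

The flow $\eta$ of $u$ is bi-Lipschitz and preserves measure, and $\ddot\eta=\mathsf a\circ\eta$. Put $Z=\nabla\eta$ and $\varpi=\pi\circ\eta$. Then $Z$, $Z^{-1}$ and $\dot Z$ are bounded, and $\|\ddot Z\|_{L^p}+\norm\varpi_{L^p}\les p$. Testing \eqref{eq:stokes} with $\xi\circ\eta^{-1}$, for any $\xi\in H^1$, gives
\begin{gather*}
\int\ddot\eta\cdot\xi+\Big(\alpha^2\ddot ZZ^{-1}-\varpi\,\mathrm{Id}-\Sigma(\dot ZZ^{-1})\Big):\big(\nabla\xi\,Z^{-1}\big)\,dx=0\,,\\
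\tr(\ddot ZZ^{-1})=\tr\big((\dot ZZ^{-1})^2\big)\,.
\end{gather*}
We subtract these identities for the two solutions, keep the coefficient $Z_1^{-1}$ on the left, and change variables by $\eta_1$. The functions $b=(\ddot\eta_1-\ddot\eta_2)\circ\eta_1^{-1}$ and $\varsigma=(\varpi_1-\varpi_2)\circ\eta_1^{-1}$ then solve
\[
b-\alpha^2\Delta b+\nabla\varsigma=\Div H\,,\qquad\Div b=f\,,
\]
where
\[
(|H|+|f|)\circ\eta_1\les|\dot Z_1-\dot Z_2|+|Z_1-Z_2|\big(1+|\ddot Z_2|+|\varpi_2|\big).
\]
Let $y=\norm{Z_1-Z_2}_{L^2}+\|\dot Z_1-\dot Z_2\|_{L^2}$. By the $L^2$ estimate for the Stokes system, H\"older's inequality, and the boundedness of $Z_1-Z_2$,
\[
\|\ddot Z_1-\ddot Z_2\|_{L^2}\les\norm{\nabla b}_{L^2}\les y+p\norm{Z_1-Z_2}_{L^{2p/(p-2)}}\les p\,y^{1-2/p}\,.
\]
This is \eqref{eq:osgood}, and so $Z_1=Z_2$. Both velocities have zero mean, hence $\eta_1=\eta_2$ and $u_1=u_2$.
\end{proof}

\begin{proof}[The case of $H^2(\T^2)$]
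Write $(u,\xi)_\alpha=\int(u-\alpha^2\Delta u)\cdot\xi$ and $[u,\varphi]=u\cdot\nabla\varphi-\varphi\cdot\nabla u$. For $u\in L^\infty_tH^2_x$, \eqref{eq:weak} says that
\[
\frac d{dt}(u,\varphi)_\alpha=(u,[u,\varphi])_\alpha-\nu\int\nabla u:\nabla\varphi
\]
for time independent, divergence free $\varphi$. The right side is bounded by $C\norm\varphi_{H^1}$, so $u$ is Lipschitz in time with values in $H^1$. We may therefore test the difference of the two equations with $v=u_1-u_2$. Let $y=(v,v)_\alpha$. Since $[v,v]=0$,
\[
\frac12\dot y\leq(v,[u_2,v])_\alpha\les\int|\nabla u_2|\big(|v|^2+|\nabla v|^2\big)+|\nabla^2u_2|\,|v|\,|\nabla v|\,dx\,.
\]
We have $\norm{\nabla u_2}_{L^p}\les p$, and $v$ is bounded in $H^2\subset W^{1,4}$. Interpolation gives
\[
\norm v_{W^{1,2p/(p-1)}}\les\norm v_{H^1}^{1-2/p}\,,\qquad\norm v_{L^\infty}\les p\norm v_{H^{1+2/p}}\les p\norm v_{H^1}^{1-2/p}\,,
\]
and \eqref{eq:osgood} follows.
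\end{proof}

\section{Proof of Lemma~\ref{lem:ring}}\label{app:ring}

The ring depends on a large parameter $R$. In this appendix $o(1)$ refers to $R\to\infty$, and all estimates are uniform in $R$ and $m$.

\emph{Step 1: reduction to one dimension.} Given $W\in C_c^\infty(\R)$, let $\Psi$ be the radial function which vanishes at infinity and satisfies $\Psi'(r)=rW(s)$, where $s=\log r$. It is constant near the origin. We have $U=Wy^\perp$, $Q=r^{-2}D^2(D+2)W$, and
\[
\frac{Q'(r)}r=r^{-4}B(s)\,,\qquad B:=D^2(D^2-4)W\,.
\]
The operator $\cL$ annihilates radial functions. By \eqref{eq:modes}, for $m\geq4$,
\begin{equation}\label{eq:Lm}
\cL\big(r^{-3}h\,e^{im\theta}\big)=-im\,r^{-3}\big(Wh-B\,\cG_m*h\big)e^{im\theta}\,.
\end{equation}
By \eqref{eq:Gm}, $m\cG_m(s)$ is positive and strictly decreasing in both $m$ and $|s|$. Also $\cG_4(0)=\frac1{240}$ and $\cG_4(s)\les e^{-3|s|}$.

\emph{Step 2: the profile.} The function $E(s)=-\frac18|s|-\frac1{16}e^{-2|s|}$ is a fundamental solution of $D^2(D^2-4)$. Let $d\in(0,\frac12)$ solve $2d-1+e^{-2d}=\frac1{15}$, and put $W_0(s)=E(s)-E(s-d)$. Then
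\begin{equation}\label{eq:resonance}
W_0(0)=-W_0(d)=\cG_4(0)\,.
\end{equation}
The function $W_0$ is bounded and continuous, and its derivatives decay exponentially at infinity. Let $\chi\in C_c^\infty(-\frac32,\frac32)$ equal $1$ on $[-1,1]$, and let $\varrho\geq0$ be a mollifier supported in $[-\frac1R,\frac1R]$. We define
\[
W=\varrho*\big(\chi(\cdot/R)\,W_0\big).
\]
Then
\[
B=\varrho-\varrho(\cdot-d)+\tilde B\,,\qquad\supp\tilde B\subset\{R-1\leq|s|\leq2R\}\,,\qquad\|\tilde B\|_{L^1}\les R^{-1}\,.
\]
The last bound holds because each term of $\tilde B$ contains either a derivative of $W_0$ or at least two derivatives of the cutoff.

Let $I=[-3R,3R]$ and $\Lambda=(B^2+R^{-4})^{1/2}$. We take $\An_0=\{|s|\leq2R\}$, $\An=\{s\in I\}$ and $w=r^4/\Lambda$. If $g=r^{-3}\Lambda^{1/2}f(s)e^{im\theta}$, then $\norm g^2=2\pi\norm f_{L^2(I)}^2$, and by \eqref{eq:Lm} the operator $\cL$ acts on $f$ as $-imM_m$, where
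\[
M_mf=Wf-B\Lambda^{-1/2}\,\cG_m*(\Lambda^{1/2}f)\,.
\]
From now on $\langle\cdot,\cdot\rangle$ and $\norm\cdot$ refer to $L^2(I)$. The functions $p_1=\varrho^{1/2}$ and $p_2=\varrho(\cdot-d)^{1/2}$ are orthonormal. Since $\norm{\Lambda-|B|}_{L^1(I)}\leq6/R$, in $L^2(I)$ we have
\[
\Lambda^{1/2}=p_1+p_2+o(1)\,,\qquad B\Lambda^{-1/2}=p_1-p_2+o(1)\,.
\]
The kernels $m\cG_m$ are uniformly bounded. Therefore, in operator norm,
\begin{equation}\label{eq:Mm}
mM_m=mW-T_m+o(1)\,,\qquad T_mf=(p_1-p_2)\;m\cG_m*\big((p_1+p_2)f\big).
\end{equation}

\emph{Step 3: the frequencies $m\geq8$.} We have $\re\langle-imM_mf,f\rangle=\im\langle mM_mf,f\rangle$. In \eqref{eq:Mm}, the operator $W$ and the two diagonal blocks of $T_m$ are self-adjoint. The off-diagonal blocks have norm at most $m\cG_m(d-2/R)$. Hence
\begin{equation}\label{eq:high}
\im\langle mM_mf,f\rangle\leq\big(8\cG_8(d)+o(1)\big)\norm f^2\qquad(m\geq8)\,.
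\end{equation}

\emph{Step 4: the frequency $m=4$.} In \eqref{eq:Mm}, replace $W$ by $W_0(0)$ on $\supp p_1$ and by $W_0(d)$ on $\supp p_2$. Replace the kernel $\cG_4$ by $\cG_4(0)$ in the diagonal blocks and by $\cG_4(d)$ in the other two. This gives an operator $M^\circ=M_4+o(1)$. By \eqref{eq:resonance},
\[
M^\circ p_1=\cG_4(d)\,p_2\,,\qquad M^\circ p_2=-\cG_4(d)\,p_1\,,
\]
and $M^\circ$ is self-adjoint on the invariant subspace $\{p_1,p_2\}^\perp$. So $M^\circ$ is normal. It has the simple eigenvalue $i\cG_4(d)$, with eigenvector $f^\circ=(p_1-ip_2)/\sqrt2$, and the rest of its spectrum lies in the closed lower half plane.

The resolvent of $M^\circ$ is bounded, uniformly in $R$, on a fixed small circle around $i\cG_4(d)$. The corresponding Riesz projection $\Pi$ of $M_4$ is therefore within $o(1)$ of the orthogonal projection onto $f^\circ$, and it has rank one. Thus $M_4$ has an algebraically simple eigenvalue $c=i\cG_4(d)+o(1)$, with eigenvector $f_*=f^\circ+o(1)$. If $\Pi f=0$, then $|\langle f,f^\circ\rangle|\leq o(1)\norm f$, and
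\begin{equation}\label{eq:low}
\im\langle M_4f,f\rangle\leq\cG_4(d)\,|\langle f,f^\circ\rangle|^2+o(1)\norm f^2\leq o(1)\norm f^2\,.
\end{equation}
We set $\lambda=-4ic$, so that $\sigma=4\cG_4(d)+o(1)$. We fix $\sigma'$ strictly between $8\cG_8(d)$ and $4\cG_4(d)$.

Let $h_*=\Lambda^{1/2}f_*$ and $\xi=(\cG_4*h_*)/(W-c)$. The eigenvalue equation says that $h_*=B\xi$. Since $\cG_4$ gains derivatives, $h_*$ and $\xi$ are smooth. As $\cG_4$ is even, for every $h$ we have
\[
\int(Wh-B\,\cG_4*h)\,\xi\,ds=\int h\,\big(W\xi-\cG_4*(B\xi)\big)\,ds=c\int h\,\xi\,ds\,.
\]
So $f\mapsto\int\Lambda^{1/2}f\xi\,ds$ is a nonzero left eigenvector of $M_4$ for the simple eigenvalue $c$. Its kernel is therefore $\ker\Pi$, and $\int h_*\xi\,ds\neq0$. We define
\[
\phi=r^{-3}h_*\,e^{4i\theta}\,,\qquad\zeta=\Big(2\pi\int h_*\xi\,ds\Big)^{-1}r\,\xi\,e^{-4i\theta}\,.
\]
The first property of the lemma follows. A real symmetric $g$ contains only the frequencies $m\in4\mathbb Z$, and $\pm m$ contribute equally to the quadratic form of $\cL$. So \eqref{eq:high} and \eqref{eq:low} give the second property for large $R$.

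\emph{Step 5: the coefficient $c_*$.} Direct computation gives
\[
\mom[\phi]=2\pi\int h_*e^{3s}\,ds\,,\qquad a\big[\nabla^\perp(r^{-2}e^{4i\theta})\cdot\nabla Q\big]=-4i\,\frac{\int h_*e^{-3s}\,ds}{\int h_*\xi\,ds}\,.
\]
Since $f_*=f^\circ+o(1)$,
\[
\int_{|s|\leq1}h_*e^{\pm3s}\,ds=\frac{1-ie^{\pm3d}}{\sqrt2}+o(1)\,,\qquad\int_{|s|\leq1}|h_*|\,ds\les1\,.
\]
Let $J=\int|h_*|e^{3|s|}\,ds$. Because $\cG_4(s-s')\les e^{-3|s|}e^{3|s'|}$ and $|W-c|\geq\im c\gtrsim1$, we have $|h_*(s)|\les|B(s)|\,e^{-3|s|}J$. Hence
\[
\int_{|s|>1}|h_*|e^{3|s|}\,ds\les\|\tilde B\|_{L^1}J\les J/R\,.
\]
For large $R$ this shows first that $J\les1$, and then that the region $|s|>1$ contributes $o(1)$. Both integrals $\int h_*e^{\pm3s}\,ds$ are therefore nonzero, and $c_*\neq0$. Fixing a large $R$ completes the proof.\qed

\end{document}
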